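# Uniqueness for square and cubic partial sums of trigonometric series

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $T=\sum_{k\in\mathbb Z^d}c_ke^{ik\cdot x}$ be a formal trigonometric series on $\mathbb T^d=\mathbb R^d/(2\pi\mathbb Z)^d$, $d\ge 2$. Let $\Omega\subset\mathbb R^d$ be a compact convex set with the origin in its interior, and let $\rho$ be its Minkowski functional. The partial sums of $T$ over the dilates of $\Omega$ are
$$S_RT(x)=\sum_{\rho(k)\le R}c_ke^{ik\cdot x}.\tag{1.1}$$
The uniqueness problem asks whether all $c_k$ must vanish if $S_RT(x)\to0$ at every point $x$.

In one dimension this is Cantor's theorem [8]. For spherical sums it was proved by Shapiro [16] under a growth condition on the coefficients. The condition was removed by Cooke [10] for $d=2$ and by Bourgain [7] in general; see also Ash and Wang [5]. For unrestricted rectangular convergence uniqueness is due to Ash and Welland [6] for $d=2$, and to Tetunashvili [18] and Ash, Freiling and Rinne [2] for all $d$.

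The case $\Omega=[-1,1]^d$ of *square* or *cubic* convergence is recorded as an open problem in the surveys [1], [4]. There are theorems under other hypotheses. Talalyan [17] replaces pointwise convergence of the cubic sums by convergence of their integral means, and Gevorkyan [12] imposes a condition on the majorant of the Riemann means. To our knowledge it was not known whether square convergence to zero everywhere implies uniqueness, even for $d=2$ and coefficients tending to zero.

We solve the problem for double and triple series with bounded coefficients. More generally, with $\langle k\rangle=1+|k|$, we shall work under

**Condition $(\mathcal G_\beta)$.** $\quad\sup_{k\in\mathbb Z^d}\langle k\rangle^{-\beta}|c_k|<\infty$.

This condition makes $T$ a distribution. The critical exponent for our results is
$$\beta_d=\frac{3-d}{2}.$$
The general statements are Theorems I and II below. They contain the following.

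**Theorem 1.1.** *Suppose that $S_RT(x)\to0$ for every $x\in\mathbb T^d$. Then all $c_k$ vanish in each of the following cases.*

*(i) $d=2$, $\Omega$ is the square, and $c_k=O(\langle k\rangle^{1/2})$.*

*(ii) $d=3$, $\Omega$ is the cube, and the $c_k$ are bounded.*

*(iii) $d=2$, $\Omega$ is arbitrary, and $c_k=O(\langle k\rangle^{\beta})$ for some $\beta<1/2$.*

*Remarks.* (a) The growth condition is a real restriction. Ash and Wang [3] constructed everywhere square convergent double series whose coefficients grow at any prescribed subexponential rate. We do not settle the problem for arbitrary coefficients. For $d\ge4$ our hypothesis requires the coefficients to decay, although it still admits series which are not in $L^2$.

(b) Part (iii) covers triangular and all other convex polygonal sums. No smoothness, curvature or symmetry of $\Omega$ is used.

Below the critical exponent, convergence can be replaced by summability. Fix a nonincreasing $m\in C^\infty(\mathbb R)$ with $m=1$ on $(-\infty,1]$ and $m=0$ on $[2,\infty)$. For real $N\ge1$ let
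$$V_NT(x)=\sum_k m\big(\rho(k)/N\big)c_ke^{ik\cdot x}=-\int_1^2m'(t)\,S_{tN}T(x)\,dt.\tag{1.2}$$
At any point where the partial sums are bounded, or converge, so do these means, with the same bound or limit.

**Theorem I.** *Let $\Omega$ be arbitrary and suppose that $(\mathcal G_\beta)$ holds for some $\beta<\beta_d$. Assume that $\sup_N|V_NT(x)|<\infty$ for every $x$, and that $V_NT\to f$ almost everywhere, where $f\in L^2(\mathbb T^d)$. Then $T$ is the Fourier series of $f$.*

The range of $\beta$ in Theorem I is sharp.

**Proposition 1.2.** *Let $\Omega$ be the Euclidean unit ball, $d\ge2$. There is a nonzero series $T$ satisfying $(\mathcal G_{\beta_d})$ such that $V_NT(x)\to0$ for every $x$.*

For the cube we can reach the limiting exponent by using the partial sums themselves. This is needed for parts (i) and (ii) of Theorem 1.1.

**Theorem II.** *Let $\Omega=[-1,1]^d$ and suppose that $(\mathcal G_{\beta_d})$ holds. Assume that $\sup_R|S_RT(x)|<\infty$ for every $x$, and that $S_RT\to f$ almost everywhere, where $f\in L^2(\mathbb T^d)$. Then $T$ is the Fourier series of $f$.*

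We also obtain an analogue of Young's theorem on countable exceptional sets.

**Corollary 1.3.** *If in addition $c_k\to0$ as $|k|\to\infty$, then in Theorems I and II the supremum need only be finite outside a countable set.*

The closest earlier argument is the proof of Cantor's theorem by Kozma and Olevskiĭ [13], which avoids the Riemann function. They use Baire's theorem to bound the partial sums on a portion of the support of $T$. They then pair $T$ with a partial sum to obtain, roughly, $\|S_NT\|_2^2\lesssim\|S_{N^{3/2}}T\|_2$. We follow this scheme.

Their proof is one-dimensional and relies on Rajchman's localization principle, which fails for square sums. We replace that principle by a commutator estimate based on the convexity of $\rho$. We estimate the pairing by truncating the test function, which works for distributions of Sobolev order greater than $-3/2$. In the limiting case we first improve the order of $T$ by applying the same pairing on the faces of the cube.

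*Structure of the paper:* The pairing estimate is proved in §2 and the commutator estimate in §3. In §4 we combine them to obtain a local uniqueness statement and Theorem I. Theorem II and Corollary 1.3 are proved in §5, and Proposition 1.2 in §6.

## 2. Estimates by truncation

Tori carry normalized Lebesgue measure. For a distribution $g$ and a smooth function $\varphi$ on $\mathbb T^D$ we write $\langle g,\varphi\rangle=\sum_k\widehat g(k)\overline{\widehat\varphi(k)}$, and
$$\|g\|_{(R)}=\Big(\sum_{|k|\le R}|\widehat g(k)|^2\Big)^{1/2},\qquad \|\varphi\|_{H^j}=\Big(\sum_k\langle k\rangle^{2j}|\widehat\varphi(k)|^2\Big)^{1/2}.$$
Second differences are denoted by $\Delta_h^2u(x)=u(x+h)-2u(x)+u(x-h)$.

Bourdaud and Meyer [9] and Oswald [14] showed that $u\mapsto|u|$ is bounded on $H^s$ for $0\le s<3/2$. We need the following elementary form of their result.

**Lemma 2.1.** *For real $u\in C^2(\mathbb T)$ and $0<h\le1$,*
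$$\big\|\Delta_h^2|u|\big\|_2\lesssim h^2\|u''\|_2+h^{3/2}\|u'\|_2^{1/2}\|u''\|_2^{1/2}.$$

*Proof.* Let $I_x=[x-h,x+h]$ and $g(x)=h\int_{I_x}|u''(t)|\,dt$, so that $\|g\|_2\le2h^2\|u''\|_2$. If $u$ has no zero in $I_x$, then $\big|\Delta_h^2|u|(x)\big|=|\Delta^2_hu(x)|\le g(x)$. If $u(z)=0$ for some $z\in I_x$, then $|u|\le2h|u'(z)|+2g(x)$ on $I_x$.

Let $Z$ be the set of zeros of $u$ at which $u'\ne0$. These zeros are isolated, and the two cases give
$$\big\|\Delta_h^2|u|\big\|_2^2\lesssim h^4\|u''\|_2^2+h^3\sum_{z\in Z}u'(z)^2.$$
For $z\in Z$ let $z^+\in(z,z+2\pi]$ be the next zero of $u$. By Rolle's theorem $u'$ vanishes somewhere in $(z,z^+)$, so $u'(z)^2\le2\int_z^{z^+}|u'u''|$. The arcs $(z,z^+)$ are disjoint. Hence $\sum_{z\in Z}u'(z)^2\lesssim\|u'\|_2\|u''\|_2$. ∎

The next proposition applies truncation in the manner familiar from spectral synthesis in Dirichlet spaces (see Deny [11]).

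**Proposition 2.2.** *Let $D\ge1$, $0\le s<3/2$ and $1\le N\le M$. Let $W$ be a distribution on $\mathbb T^D$ with*
$$\|W\|_{(R)}\le AR^s\quad\text{for all }R\ge M.$$
*Let $\Phi\in C^\infty(\mathbb T^D)$ satisfy $|\Phi|\le B$ on $\operatorname{supp}W$, and $\|\Phi\|_{H^j}\le LN^j$ for $j=1,2$. Then*
$$|\langle W,\Phi\rangle|\le C_{D,s}\Big(B\,\|W\|_{(M)}+A\,L\,N^{3/2}M^{s-3/2}\Big).\tag{2.1}$$

*Proof.* We may assume that $\Phi$ is real. For $b>B$ let
$$G=\tfrac12\big(|\Phi+b|-|\Phi-b|\big).$$
Then $|G|\le b$, and $G=\Phi$ on the open set $\{|\Phi|<b\}$, which contains $\operatorname{supp}W$.

Apply Lemma 2.1 to $\Phi\pm b$ on lines parallel to the coordinate vector $e_\mu$, and use the Cauchy–Schwarz inequality in the other variables. This gives
$$\|\Delta^2_{he_\mu}G\|_2\lesssim L(hN)^{3/2},\qquad 0<h\le 1/N.$$
Take $h=1/R$ with $R\ge N$. Since $\sum_\mu\sin^4(k_\mu/2R)\gtrsim1$ for $R<|k|\le2R$, Parseval's identity yields
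$$\Big(\sum_{R<|k|\le2R}|\widehat G(k)|^2\Big)^{1/2}\lesssim L(N/R)^{3/2}.$$
We use this with $R=2^jM$, $j\ge0$, and use $\|G\|_2\le b$ for $|k|\le M$. Since $s<3/2$,
$$\sum_k|\widehat W(k)\widehat G(k)|\le b\,\|W\|_{(M)}+C_{D,s}\,AL\,N^{3/2}M^{s-3/2}.\tag{2.2}$$

Let $\eta_\varepsilon\ge0$ be a smooth approximate identity supported in $\{|x|\le\varepsilon\}$. For small $\varepsilon$ the function $(\Phi-G)*\eta_\varepsilon$ vanishes near $\operatorname{supp}W$, so $\langle W,\Phi*\eta_\varepsilon\rangle=\langle W,G*\eta_\varepsilon\rangle$. By (2.2) and dominated convergence,
$$\langle W,\Phi\rangle=\sum_k\widehat W(k)\overline{\widehat G(k)}.$$
Now let $b\downarrow B$ in (2.2). ∎

## 3. Localization

From now on implicit constants may depend on $\Omega$, $m$, $T$, $f$, the cutoff functions and the exponents. They never depend on the frequency parameters $N$, $M$, $R$, $n$.

Replacing $\Omega$ by a dilate does not affect the theorems. We may therefore assume that
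$$\kappa^{-1}|\xi|\le\rho(\xi)\le|\xi|$$
for some $\kappa\ge1$, as is already the case for $[-1,1]^d$. The convex function $\rho$ then has Lipschitz constant at most $1$.

We shall often use the inequality $\langle k-l\rangle^\beta\le\langle k\rangle^\beta\langle l\rangle^{|\beta|}$. It shows in particular that $(\mathcal G_\beta)$ is preserved when $T$ is multiplied by a smooth function.

Let $N\ge8$ and $v(k)=m(\rho(k)/N)$. On functions on $\mathbb Z^d$ define $\tau_lv(k)=v(k-l)$ and $\delta_\mu=\tau_{e_\mu}-1$.

**Lemma 3.1.** *For $1\le\mu,\nu\le d$ the function $\delta_\mu\delta_\nu v$ is supported where $N/2\le|k|\le3\kappa N$, and*
$$\sum_k|\delta_\mu\delta_\nu v(k)|^2\lesssim N^{d-3}.$$

*Proof.* The assertion on the support follows from the Lipschitz bound for $\rho$. Squaring $\tau_{e_\mu+e_\nu}-1=\tau_{e_\nu}\delta_\mu+\delta_\nu$ gives
$$2\tau_{e_\nu}\delta_\mu\delta_\nu=(\tau_{e_\mu+e_\nu}-1)^2-\tau_{2e_\nu}\delta_\mu^2-\delta_\nu^2.$$
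So it suffices to estimate $\Delta_w^2v$ for $w\in\mathbb Z^d$ with $0<|w|\le2$. This function is supported where $|k|\le 3\kappa N$. By convexity $0\le\Delta_w^2\rho\le4$, and Taylor's formula for $m$ gives
$$|\Delta_w^2v(k)|\lesssim N^{-1}\Delta_w^2\rho(k)+N^{-2}.$$

Along a progression $k_0+\mathbb Zw$ the increments $\rho(k+w)-\rho(k)$ are nondecreasing and lie in $[-2,2]$. Hence the sum of $\Delta_w^2\rho$ over the progression is at most $4$. Only $O(N^{d-1})$ of these progressions meet the ball $\{|k|\le3\kappa N\}$. It follows that
$$\sum_k|\Delta_w^2v(k)|^2\lesssim N^{-2}N^{d-1}+N^{-4}N^d\lesssim N^{d-3}.\qquad∎$$

Since the multiplier $v$ need not be smooth, distant parts of $T$ contribute to $\chi V_NT$. The next result shows that their contribution is bounded in $L^2$.

**Proposition 3.2.** *Suppose that $(\mathcal G_{\beta_d})$ holds. For $\chi\in C^\infty(\mathbb T^d)$ and $N\ge8$ put*
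$$E_N=\chi V_NT-V_N(\chi T),\qquad e(N)=1+N^{-1}\sum_{\mu=1}^d\|(\partial_\mu\chi)T\|_{(3\kappa N)}.$$
*Then*
$$\|E_N\|_{H^j}\lesssim N^je(N),\qquad j=0,1,2,\tag{3.1}$$
$$|\langle\chi T,E_N\rangle|\lesssim 1+e(N)\,\|\chi T\|_{(3\kappa N)}.\tag{3.2}$$

*Proof.* We have
$$\widehat{E_N}(k)=\sum_l\widehat\chi(l)\,c_{k-l}\,(\tau_l-1)v(k).\tag{3.3}$$
Telescoping along a shortest lattice path from $0$ to $l$ writes $\tau_l-1$ as a sum of terms $\pm\tau_q\delta_\mu$ with $|q|\le|l|$. There are $|l_\mu|$ terms with index $\mu$, each having the sign of $l_\mu$. We now write $\tau_q=1+(\tau_q-1)$ and expand $\tau_q-1$ in the same way. The result is
$$\tau_l-1=\sum_\mu l_\mu\delta_\mu+\mathcal R_l,$$
where $\mathcal R_l$ is a sum of $O(|l|^2)$ terms $\pm\tau_p\delta_\mu\delta_\nu$ with $|p|\le|l|$.

The first order terms contribute
$$-i\sum_\mu\delta_\mu v(k)\,\widehat{(\partial_\mu\chi)T}(k)$$
to (3.3). As $\delta_\mu v$ is $O(N^{-1})$ and supported in $\{|k|\le3\kappa N\}$, this part satisfies (3.1).

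On the support of $\tau_p\delta_\mu\delta_\nu v$ we have $|k-p|\approx N$. There $\langle k\rangle\lesssim N\langle l\rangle$ and $|c_{k-l}|\lesssim N^{\beta_d}\langle l\rangle^{|\beta_d|}$. By Lemma 3.1,
$$\Big(\sum_k\langle k\rangle^{2j}\,|c_{k-l}\,\mathcal R_lv(k)|^2\Big)^{1/2}\lesssim\langle l\rangle^{C}N^{j+\beta_d+(d-3)/2}=\langle l\rangle^CN^j.$$
Summing against the rapidly decreasing sequence $\widehat\chi(l)$ proves (3.1).

In $\langle\chi T,E_N\rangle$ the frequencies $|k|\le3\kappa N$ are handled by (3.1) and the Cauchy–Schwarz inequality. If $|k|>3\kappa N$, only terms with $|k-l|\le2\kappa N$ occur in (3.3), and for these $|l|\ge|k|/3$. Hence $\widehat{E_N}(k)$ decreases faster than any power of $|k|$ in this range, uniformly in $N$. These frequencies contribute $O(1)$, and (3.2) follows. ∎

## 4. Uniqueness for smooth means

**Definition.** A distribution $T$ has *growth $s$ on an open set $U$* if $\|\chi T\|_{(R)}=O(R^s)$ for every $\chi\in C_c^\infty(U)$.

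Both theorems will be reduced to the following local statement.

**Proposition 4.1.** *Suppose that $(\mathcal G_{\beta_d})$ holds and that $V_NT\to f\in L^2(\mathbb T^d)$ almost everywhere. Let $K=\operatorname{supp}(T-f)$. Let $U$ be an open set such that*

*(a) $V_NT$ is bounded on $K\cap U$, uniformly in $N$;*

*(b) $T$ has growth $s$ on $U$ for some $s\in(0,3/2)$.*

*Then $K\cap U=\emptyset$.*

*Proof.* Fix $\chi\in C_c^\infty(U)$ and put
$$a(N)=1+\|\chi T\|_{(N)},\qquad W=\chi(T-f),\qquad\Phi_N=\chi V_NT=V_N(\chi T)+E_N.$$
We first show that, for every $s$ as in (b) and all $N\ge9\kappa^2$,
$$a(N)^2\lesssim a(N^{3/2})+N^{\frac{5s}2-\frac34}.\tag{4.1}$$
Note that $N^{3/2}\ge3\kappa N$ in this range.

By (b), applied to $\chi$ and to its derivatives, $a(N)\lesssim N^s$ and $e(N)\lesssim1+N^{s-1}$. Thus (3.1) gives
$$\|\Phi_N\|_{H^j}\lesssim N^j\big(a(2\kappa N)+e(N)\big)\lesssim N^{j+s},\qquad j=0,1,2.\tag{4.2}$$
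Since $v\ge0$, and $v(k)=1$ for $|k|\le N$,
$$\|\chi T\|_{(N)}^2\le\langle\chi T,V_N(\chi T)\rangle=\langle W,\Phi_N\rangle+\langle\chi f,\Phi_N\rangle-\langle\chi T,E_N\rangle.\tag{4.3}$$

The support of $W$ lies in $K\cap U$, where $\Phi_N$ is uniformly bounded by (a). Moreover $\|W\|_{(R)}\lesssim a(R)\lesssim R^s$. Proposition 2.2, with $L\approx N^s$ and $M=N^{3/2}$, yields
$$|\langle W,\Phi_N\rangle|\lesssim a(N^{3/2})+N^{s+\frac32}N^{\frac32(s-\frac32)}=a(N^{3/2})+N^{\frac{5s}2-\frac34}.$$
By (4.2) and (3.2), the last two terms in (4.3) are bounded by a constant times
$$e(N)\,a(3\kappa N)\lesssim a(N^{3/2})+N^{2s-1}.$$
As $2s-1\le\frac{5s}2-\frac34$, this proves (4.1).

Inserting $a(N^{3/2})\lesssim N^{3s/2}$ into (4.1), we find $a(N)\lesssim N^{s'}$ with
$$s'=\max\Big\{\frac{3s}4,\ \frac{5s}4-\frac38\Big\}=s-\frac14\min\Big\{s,\ \frac32-s\Big\}.$$
Since $\chi$ was arbitrary, $T$ has growth $s'$ on $U$. The iterates of $s\mapsto s'$ decrease to $0$, so after finitely many steps we obtain (b) with $s=1/4$.

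For this value of $s$, (4.1) becomes
$$a(N)^2\le C_0\,a(N^{3/2}),\qquad N\ge9\kappa^2.$$
Iterating gives
$$\big(a(N)/C_0\big)^{2^j}\le a\big(N^{(3/2)^j}\big)/C_0\lesssim N^{(3/2)^j/4}.$$
Take $2^j$-th roots and let $j\to\infty$. We conclude that $a(N)\le C_0$.

By (4.2) the functions $\Phi_N$ are now bounded in $L^2$. They converge to $\chi f$ almost everywhere, and hence in $L^1$. They also converge to $\chi T$ in the sense of distributions. Therefore $\chi(T-f)=0$ for all $\chi\in C_c^\infty(U)$. ∎

We shall use Baire's theorem in the following form.

**Lemma 4.2.** *Let $K\subset\mathbb T^d$ be compact and nonempty, and let $F:K\to[0,\infty]$ be lower semicontinuous. Suppose either that $F$ is finite everywhere, or that $K$ has no isolated points and $F$ is finite outside a countable set. Then there is an open set $U$ meeting $K$ such that $F$ is bounded on $K\cap U$.*

*Proof.* The set $K$ is covered by the closed sets $\{F\le j\}$, $j\in\mathbb N$, together with, in the second case, countably many nowhere dense points. So one of the sets $\{F\le j\}$ has nonempty interior in $K$. ∎

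**Proof of Theorem I.** We may assume that $-d/2<\beta<\beta_d$. Then $(\mathcal G_{\beta_d})$ holds, and $T$ has growth $\beta+d/2\in(0,3/2)$ on $\mathbb T^d$.

Suppose that $K=\operatorname{supp}(T-f)$ is nonempty. Lemma 4.2, applied to $F=\sup_N|V_NT|$, gives an open set $U$ which meets $K$ and satisfies (a). This contradicts Proposition 4.1. Hence $T=f$. ∎

## 5. Cubic sums in the limiting case

In this section $\rho(k)=|k|_\infty=\max_\mu|k_\mu|$. Condition $(\mathcal G_{\beta_d})$ gives only growth $3/2$, which is not enough for Proposition 4.1. We shall improve this exponent on a portion of $\operatorname{supp}(T-f)$.

For $n\in\mathbb Z$ and $1\le\mu\le d$ define the *face polynomials*
$$p_n^\mu(x)=\sum_{k:\ k_\mu=n,\ |k|_\infty=|n|}c_k\exp\Big(i\sum_{\nu\ne\mu}k_\nu x_\nu\Big).$$
They do not depend on $x_\mu$. When $\mu=1$ we write $x=(x_1,x')$ and $k=(k_1,k')$.

The following lemma takes the place of the Cantor–Lebesgue theorem.

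**Lemma 5.1.** *Suppose that $(\mathcal G_{\beta_d})$ holds and that $\sup_R|S_RT|$ is finite outside a countable set. Then for every $x\in\mathbb T^d$, every $\mu$ and every $\varepsilon>0$,*
$$\sup_{n\in\mathbb Z}\langle n\rangle^{-\varepsilon}|p_n^\mu(x)|<\infty.$$

*Proof.* Let $\mu=1$ and fix $x'$. For $n\ge1$ the function $q_n(t)=S_nT(t,x')$ is a trigonometric polynomial of degree at most $n$. Its coefficients at $\pm n$ are $p^1_{\pm n}(x')$. Jensen's inequality for the polynomials $e^{int}q_n(\pm t)$ in the variable $e^{it}$ gives
$$\log|p_{\pm n}^1(x')|\le\frac1{2\pi}\int_0^{2\pi}\log|q_n(t)|\,dt.$$

We have $|q_n|\le Cn^{2d}$ for some $C\ge1$, and $\sup_n|q_n(t)|$ is finite for almost every $t$. Choose $\lambda\ge1$ so that this supremum exceeds $\lambda$ only on a set of normalized measure at most $\varepsilon/2d$. Then
$$\log|p^1_{\pm n}(x')|\le\log\lambda+\frac\varepsilon{2d}\log(Cn^{2d}),$$
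which proves the lemma. ∎

**Proposition 5.2.** *Suppose that $(\mathcal G_{\beta_d})$ holds. Let $f\in L^2(\mathbb T^d)$ and $K=\operatorname{supp}(T-f)$. Let $U$ be an open set such that*
$$|p_n^\mu(x)|\lesssim\langle n\rangle^{1/6}\quad\text{for all }x\in K\cap U,\ n\in\mathbb Z,\ 1\le\mu\le d.\tag{5.1}$$
*Then $T$ has growth $17/12$ on $U$.*

*Proof.* For a distribution $g$ on $\mathbb T^d$ let
$$g_n=\sum_{k'}\widehat g(n,k')e^{ik'\cdot x'}.$$
This is a distribution on $\mathbb T^{d-1}$, supported in the projection of $\operatorname{supp}g$ under $x\mapsto x'$. Let $\gamma$ be the indicator function of the cone $\{k:|k'|_\infty\le|k_1|\}$, and let $P$ be the Fourier multiplier with symbol $\gamma$. Then $(PT)_n=p^1_n$.

Fix $\chi\in C_c^\infty(U)$, let $n\neq0$, and write $r=|n|$. Put
$$W_n=\big(\chi(T-f)\big)_n,\qquad\Psi_n=\big(P(\chi T)\big)_n,\qquad\Phi_n=(\chi\,PT)_n=\sum_{j\in\mathbb Z}\chi_j\,p^1_{n-j}.$$
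We shall prove that
$$\|\Psi_n\|_2^2\lesssim r^{11/6}.\tag{5.2}$$
This suffices. Indeed, $\|\Psi_n\|_2^2$ is the sum of $|\widehat{\chi T}(k)|^2$ over the face $\{k_1=n,\ |k|_\infty=r\}$. Summing (5.2) over $0<|n|\le R$, and arguing in the same way in the other coordinates, we get $\|\chi T\|_{(R)}^2\lesssim R^{17/6}$.

Three estimates are needed for (5.2). First, the support of $W_n$ lies in the projection of $K\cap U$, and the norms $\|\chi_j\|_\infty$ decrease rapidly in $j$. As $p^1_{n-j}$ does not depend on $x_1$, (5.1) gives
$$|\Phi_n|\lesssim r^{1/6}\quad\text{on }\operatorname{supp}W_n.\tag{5.3}$$

Second, $\chi T$ satisfies $(\mathcal G_{\beta_d})$, and $\sum_{|k'|\le R}(r+|k'|)^{3-d}\lesssim R^2$ for $R\ge r$. Also $\|(\chi f)_n\|_2\le\|\chi f\|_2$. Hence
$$\|(\chi T)_n\|_{(R)}+\|W_n\|_{(R)}\lesssim R,\qquad R\ge r.\tag{5.4}$$
In particular $\|\Psi_n\|_{H^j}\lesssim r^{j+1}$ for $j=0,1,2$.

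Third, let $F_n=\Phi_n-\Psi_n$. With $k=(n,k')$,
$$\widehat{F_n}(k')=\sum_l\widehat\chi(l)\,c_{k-l}\,\big(\gamma(k-l)-\gamma(k)\big).$$
The last factor vanishes unless $\big||k'|_\infty-r\big|\le2|l|$. There are $O(r^{d-2}\langle l\rangle^{d-1})$ such $k'$. For each of them $r\le|k|\lesssim r\langle l\rangle$, and so $|c_{k-l}|\lesssim r^{\beta_d}\langle l\rangle^C$. Summing in $l$, we obtain
$$\|F_n\|_{H^j}\lesssim r^{\,j+\beta_d+(d-2)/2}=r^{\,j+1/2},\qquad j=0,1,2.\tag{5.5}$$
It follows that $\|\Phi_n\|_{H^j}\lesssim r^{j+1}$ for these $j$.

Now write
$$\|\Psi_n\|_2^2=\langle(\chi T)_n,\Psi_n\rangle=\langle W_n,\Phi_n\rangle+\langle(\chi f)_n,\Phi_n\rangle-\langle(\chi T)_n,F_n\rangle.$$
The second term on the right is $O(r)$. For the third we split the frequencies into $|k'|\le r$ and dyadic shells. By (5.4) and (5.5),
$$|\langle(\chi T)_n,F_n\rangle|\lesssim r\cdot r^{1/2}+\sum_{j\ge0}(2^jr)\,(2^jr)^{-2}\,r^{5/2}\lesssim r^{3/2}.$$
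To the first term we apply Proposition 2.2 on $\mathbb T^{d-1}$, with $s=1$, $N=r$, $L\approx r$ and $M=r^{5/3}$. By (5.3) and (5.4),
$$|\langle W_n,\Phi_n\rangle|\lesssim r^{1/6}\,r^{5/3}+r\cdot r^{3/2}\,r^{-5/6}\lesssim r^{11/6}.$$
This proves (5.2). ∎

**Proof of Theorem II.** The function
$$F(x)=\sup_R|S_RT(x)|+\sup_{\mu,n}\langle n\rangle^{-1/6}|p_n^\mu(x)|$$
is lower semicontinuous, and it is finite everywhere by Lemma 5.1. Suppose that $K=\operatorname{supp}(T-f)$ is nonempty. By Lemma 4.2, $F$ is bounded on $K\cap U$ for some open set $U$ which meets $K$.

By (1.2), $V_NT\to f$ almost everywhere and hypothesis (a) of Proposition 4.1 holds. By Proposition 5.2, hypothesis (b) holds with $s=17/12<3/2$. Thus $K\cap U=\emptyset$, a contradiction. ∎

Theorem 1.1 follows from Theorems I and II with $f=0$.

**Proof of Corollary 1.3.** If $c_k\to0$, then the Fourier coefficients of $\chi(T-f)$ tend to zero for every smooth $\chi$. The coefficients of a nonzero distribution supported at a point $z$ are $Q(k)e^{-ik\cdot z}$ for a nonzero polynomial $Q$, and these do not tend to zero. Hence $K=\operatorname{supp}(T-f)$ has no isolated points.

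The proofs of both theorems now apply with the second case of Lemma 4.2, since Lemma 5.1 allows a countable exceptional set. ∎

## 6. Examples

In this section $\Omega$ is the unit ball. Let $\psi$ be the Schwartz function on $\mathbb R^d$ with Fourier transform $m(|\xi|)$. Write $\psi(x)=\psi_0(|x|)$ and $\psi_N(x)=N^d\psi(Nx)$. If $T$ is the periodization of a compactly supported distribution $u$, then Poisson summation gives
$$V_NT(x)=\sum_{l\in\mathbb Z^d}(\psi_N*u)(x+2\pi l).\tag{6.1}$$
The terms with $x+2\pi l\notin\operatorname{supp}u$ have a sum which tends to zero as $N\to\infty$.

### 6.1. Failure of Theorem I at the critical exponent

We prove Proposition 1.2. The example is a double layer on the sphere, as in Schwartz's counterexample to spectral synthesis [15], corrected by a single layer.

Let $\sigma$ be surface measure on $S^{d-1}$, and define
$$u(\varphi)=\int_{S^{d-1}}\Big(y\cdot\nabla\varphi(y)+\frac{d-1}2\varphi(y)\Big)\,d\sigma(y).$$
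Then $\widehat u(\xi)=\xi\cdot\nabla\widehat\sigma(\xi)+\frac{d-1}2\widehat\sigma(\xi)$. Both $\widehat\sigma$ and $\nabla\widehat\sigma$ are $O(|\xi|^{-(d-1)/2})$. So the periodization $T$ of $u$ satisfies $(\mathcal G_{\beta_d})$, and $c_0\ne0$.

By (6.1) it remains to show that $\psi_N*u(x)\to0$ when $|x|=1$. For $|y|=1$ and $r=|x-y|$ we have $y\cdot(x-y)=-r^2/2$. Therefore
$$\psi_N*u(x)=N^d\int_{S^{d-1}}G(N|x-y|)\,d\sigma(y),\qquad G(t)=\tfrac12\big(t\psi_0'(t)+(d-1)\psi_0(t)\big).$$
The image of $\sigma$ under $y\mapsto r$ is $C_d\,r^{d-2}(1-r^2/4)^{(d-3)/2}\,dr$ on $(0,2)$. Since $G$ decreases rapidly,
$$\psi_N*u(x)=C_dN\int_0^\infty G(t)\,t^{d-2}\,dt+O(N^{-1}).$$
The integral vanishes, because $2G(t)t^{d-2}$ is the derivative of $t^{d-1}\psi_0(t)$. ∎

### 6.2. Exceptional points

Let $d=2$ and $c_k=1$ for all $k$. Then $(\mathcal G_0)$ holds, with $0<\beta_2$, and (6.1) shows that $V_NT(x)\to0$ for every $x\ne0$. Thus the assumption $c_k\to0$ cannot be omitted when Theorem I is extended as in Corollary 1.3.
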